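\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\into}{\hookrightarrow}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{Symplectic embeddings of polydisks into polydisks and balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the four-dimensional polydisk $P(1,a)$ embeds symplectically into $P(n,d)$, where $n\ge 2$ is an integer and $d\ge n$, precisely when $a\le n(d-1)$. For the remaining polydisks, and for the ball, the corresponding question is answered up to an explicit additive error. It follows that no polydisk, however thin, fills a ball or a different polydisk. The obstructions are obtained by stretching the neck along a solid torus bounded by the Lagrangian corner of the polydisk, and then attaching leaves of Gromov's foliation one at a time to curves of increasing degree.
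\end{abstract}

\maketitle

\section{Introduction}

A \emph{symplectic embedding} of an open subset of $(\R^4=\C^2,\omega_0)$ into a symplectic four-manifold is a smooth embedding which pulls the symplectic form back to $\omega_0$. Such a map preserves volume, and one would like to know what else restricts its existence. We study this question when the domain is a \emph{polydisk} $P(a,b)=D^2(a)\times D^2(b)$, where $D^2(a)$ is the open disk of area $a$. The targets are polydisks and the balls $B^4(c)=\{\pi\|z\|^2<c\}$, together with their compactifications $S^2\times S^2$ and $\CP^2$.

We write $U\into V$ if $\lambda U$ embeds symplectically into $V$ for every $0<\lambda<1$. If in addition $U$ and $V$ have the same volume, we say that $U$ \emph{fills} $V$. After rescaling, our domain will always be $P(1,a)$ with $a\ge1$.

\subsection{Statement of the results}

The main result concerns embeddings of one polydisk into another.

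\begin{mainthm}\label{thm:polydisk}
Let $n\ge2$ be an integer and let $d\ge n$ be real. Then
\[P(1,a)\into P(n,d)\quad\Longleftrightarrow\quad a\le n(d-1).\]
More generally, suppose that $2\le c\le d$ and write $c=n+\theta$ with $n\in\Z$ and $0\le\theta<1$. Then $P(1,a)\into P(c,d)$ holds when $a\le n(d-1)$, and fails when $a>n(d-1+\theta)$.
\end{mainthm}

Thus a single symplectic fold is optimal for every target $P(2,d)$, and the longest polydisk $P(1,a)$ in the cube $P(n,n)$ has $a=n^2-n$. For fixed $c$ and $d\to\infty$, the fraction of $P(c,d)$ that can be covered by a polydisk $P(1,a)$ tends to $\lfloor c\rfloor/c$.

For the ball, let $c_B(a)$ be the infimum of the numbers $c$ for which $P(1,a)\into B^4(c)$. Comparing volumes gives $c_B(a)\ge\sqrt{2a}$.

\begin{mainthm}\label{thm:ball}
For every $a\ge7/2$ we have
\[\min_{m\ge1}\left(\frac{a+1}{m}+\frac{m+1}{2}\right)\le c_B(a)\le\min_{m\ge1}\left(\frac am+\frac{m+3}{2}\right),\]
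where $m$ runs over the integers. In particular,
\[\sqrt{2a+2}+\tfrac12\le c_B(a)\le\sqrt{2a}+\tfrac32+o(1)\qquad(a\to\infty).\]
\end{mainthm}

Sufficiently thin ellipsoids fill the ball. The two theorems show that polydisks never do.

\begin{maincor}\label{cor:fill}
No four-dimensional polydisk fills a ball. A four-dimensional polydisk fills another one only if their factors have the same areas.
\end{maincor}

All of the obstructions come from one statement about closed manifolds. Let $(X,\omega)$ be either $\CP^2$ with a multiple of the Fubini--Study form, or $S^2\times S^2$ with any product form. By a \emph{line class} we mean the class $\ell$ of a projective line in the first case, and either of $A=[S^2\times\{\mathrm{pt}\}]$ and $B=[\{\mathrm{pt}\}\times S^2]$ in the second. For $E\in H_2(X)$ put
\[N(E):=\tfrac12(E\cdot E+c_1(E)).\]
This is the number of points through which one expects an embedded curve in the class $E$ to pass. Explicitly,
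\[N(m\ell)=\tfrac12m(m+3),\qquad N(iA+mB)=(i+1)(m+1)-1.\]

\begin{mainthm}\label{thm:main}
Assume that $P(1,a)\into(X,\omega)$. Let $F_1,\dots,F_r$ be line classes with $\omega(F_j)<a$, and put $E_0=0$ and $E_j=F_1+\dots+F_j$. If $\omega(E_r)<N(E_r)$, then
\[\omega(E_j)\ge a+N(E_{j-1})+N(F_j)\]
holds for at least one $j\in\{1,\dots,r\}$.
\end{mainthm}

\begin{remark}
The exact answer for non-integral $c$ in Theorem \ref{thm:polydisk}, and the exact value of $c_B(a)$, are not determined here. In particular we do not decide whether $c_B(a)=2+a/2$ on all of $[2,4]$.
\end{remark}

\subsection{History of the problem}

We refer to F. Schlenk's book \cite{SchlenkBook} and survey \cite{SchlenkSurvey} for background.

\subsubsection{Inside the ball}
D. McDuff and F. Schlenk \cite{McDuffSchlenk} computed when an ellipsoid embeds into a ball. They found that $E(1,a)$ fills a ball as soon as $a\ge8\frac1{36}$. For polydisks, the folding construction of F. Lalonde and D. McDuff \cite{LalondeMcDuff}, as developed in \cite[Section 4.3]{SchlenkBook}, gives $c_B(a)\le2+a/2$ for $a\ge2$. Multiple folding gives $c_B(a)\le\sqrt{2a}+2+o(1)$, so that thin polydisks fill the ball asymptotically. The ECH capacities of M. Hutchings \cite{HutchingsQ} cannot tell whether they fill it exactly, since for integral $a$ the domains $P(1,a)$ and $E(1,2a)$ have the same capacities; see \cite{CGFS}.

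The first sharp obstruction beyond capacities is due to R. Hind and S. Lisi \cite{HindLisi}, who proved $c_B(2)=3$. They stretched the neck along a Lagrangian torus and analyzed the resulting foliations, and their paper is the closest precursor of ours. Hutchings \cite{HutchingsBeyond} then showed that $c_B(a)=1+a$ for $1\le a\le2$ and $c_B(a)=2+a/2$ for $2\le a\le12/5$, and gave further lower bounds for $a\le 8$. K. Christianson and J. Nelson \cite{ChristiansonNelson} extended the second formula to $a\le(5+\sqrt7)/3$. We know of no earlier bound that improves on the volume for all large $a$.

\subsubsection{Inside polydisks}
L. Guth \cite{Guth} decided when one polydisk embeds into another up to a constant factor, in every dimension. In dimension four, folding $n-1$ times embeds $P(1,a)$ into $P(n,d)$ for $a\le n(d-2)+2$. By Theorem \ref{thm:polydisk} this is optimal for $n=2$ and for no larger $n$.

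The sharp obstructions known to us all say that the inclusion cannot be improved. Hutchings \cite{HutchingsBeyond} proved this when $a$ is small compared with the aspect ratio of the target, and R. Hind and E. Opshtein \cite{HindOpshtein} did so when $c<2\le a$. The latter result is about the Lagrangian torus at the corner of the polydisk; see the work of R. Hind and E. Kerman \cite{HindKerman} for recent results on such tori. When $c>2$ the torus can be squeezed into $P(c,c)$ whatever the value of $a$, so it gives no bound on the length by itself.

\subsection{Strategy of the proof}

Our starting point is the idea used by G. Dimitroglou Rizell, E. Goodman and A. Ivrii \cite{DGI} to classify Lagrangian tori. Gromov's foliation by lines exists for the almost complex structures under consideration no matter how long a neck they contain. When the neck is stretched, the leaves that meet it are forced to split off planes of small area, and positivity of intersection controls the pieces. In \cite{DGI} these planes sweep out a solid torus bounded by the Lagrangian torus.

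The corner of a polydisk bounds two solid tori from the outset. We stretch the neck along the one that is foliated by disks of area $a$. Inside the polydisk a curve then has two options: it splits into \emph{vertical} planes of area $1$, or it has a \emph{horizontal} branch of area $a$. Lines are too small to have a horizontal branch, so every line that enters the polydisk is vertical there. A long but finite neck is enough, and we do not need the compactness theorem of symplectic field theory.

The new step is to carry this information from lines to curves of high degree. A curve that passes through $n$ points of the polydisk and is just turning from vertical to horizontal pays for both options, and has area at least about $a+n$. If there is not that much area available, the number of vertical curves through the points is invariant modulo two. By placing enough points on a leaf of the foliation, we force the leaf to split off, and so identify the counts for $E_j$ and $E_{j-1}$. Some of these points can be taken inside the polydisk. This accounts for the term $N(F_j)$ in Theorem \ref{thm:main}, without which Theorem \ref{thm:polydisk} would not be sharp. In the end we obtain a vertical curve through $N(E_r)$ points, whose area is too large.

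The count that we use is a localized version of C. H. Taubes' Gromov invariant \cite{Taubes}. Specializing points to a line is a classical device in enumerative geometry; see \cite{CaporasoHarris}. The embeddings in Section \ref{sec:embeddings} are a variant of multiple folding in which all the lifts take place over the same part of the base. They are close in spirit to the wrapping and spiralling constructions in \cite{Traynor} and \cite{Guth}.

\section{The splitting construction}\label{sec:splitting}

\subsection{Preliminaries}\label{sec:prelim}

Let $\mathcal C\subset H_2(X)$ be the set of sums of line classes, including $0$. Any two classes in $\mathcal C$ have non-negative intersection number, and a non-zero class $E\in\mathcal C$ has $N(E)\ge1$ and $c_1(E)>0$. We also have
\begin{equation}\label{eq:N}
N(E+E')=N(E)+N(E')+E\cdot E'.
\end{equation}

Let $J$ be a tame almost complex structure. A \emph{$J$-cycle} is a finite sum $\sum m_iC_i$ of distinct closed irreducible $J$-holomorphic curves with integer multiplicities $m_i\ge1$. It is \emph{smooth} if the $C_i$ are embedded and disjoint and all $m_i=1$. A \emph{line} is an embedded $J$-holomorphic sphere in a line class. We use the following standard facts, for which we refer to \cite{Gromov,McDuffLocal,McDuffRuled,HLS,Taubes,Wendl}.

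\begin{enumerate}[label=(J.\roman*)]
\item\label{J1} Distinct irreducible curves intersect positively. An irreducible curve of geometric genus $g$ in the class $E$ satisfies $c_1(E)+g-1\le N(E)$, with equality if and only if it is embedded.
\item\label{J2} If $J_i\to J$ and $Z_i$ are $J_i$-cycles in a fixed class, then a subsequence converges to a $J$-cycle, as currents and with Hausdorff convergence of the supports. Near a point where the limit is embedded with multiplicity one, the $Z_i$ are graphs converging in $C^\infty$.
\item\label{J3} Let $C$ be a smooth $J$-cycle in the class $E$. In a tubular neighborhood, the nearby $J$-cycles are the graphs of the small sections $\xi$ of the normal bundle that solve a first order equation $\mathcal F(\xi)=0$. The linearization $D_C$ of $\mathcal F$ at $0$ is a Cauchy--Riemann operator of index $2N(E)$. It is surjective if $c_1$ is positive on every component of $C$.
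\item\label{J4} In $\CP^2$ there is a line through any two points. If $X=S^2\times S^2$ contains no $J$-holomorphic sphere of negative self-intersection, then the lines in each line class foliate $X$.
\end{enumerate}

A \emph{configuration} is an ordered tuple of distinct points. If $C$ is as in \ref{J3} and passes through a configuration $\bx$ of $N(E)$ points, we call $C$ \emph{regular through $\bx$} when the restriction of $D_C$ to the sections vanishing at $\bx$ is an isomorphism.

We also need Bishop's theorem for analytic cycles in an open subset of $\C^2$. A sequence with locally bounded area has a subsequence converging to an analytic cycle, in the sense of \ref{J2}. An isolated intersection of the limit with a complex line persists in the approximating cycles. See \cite{Chirka}.

\subsection{Stretching the neck}

Assume that a neighborhood of the closure $P$ of $P(1,a)$ is symplectically embedded in $X$, and fix $0<\epsilon<1/2$.

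Identify the factor of area $a$ with $\Delta=\{|z|\le1\}$, so that its area form $\mu$ is a constant multiple of the Euclidean one. Write $D_\rho=\{|w|\le\rho\}$, and let $\nu$ be the multiple of the Euclidean area form in the $w$-plane for which $D_1$ has area $1$. For $\rho>2$ we identify the factor of area $1$ with $D_\rho$ by a radial diffeomorphism, in such a way that its area form $\nu_\rho$ equals $(1-\epsilon)\nu$ on $D_1$. Thus
\[P=\Delta\times D_\rho,\qquad\omega|_P=\mu+\nu_\rho.\]
Let $J_\rho$ be the complex structure for which $z$ and $w$ are holomorphic. It is compatible with $\omega$, and extends as a product structure to a slightly larger open polydisk $P^+$. Letting $\rho\to\infty$ stretches the neck along the solid torus $\Delta\times\partial D_1$.

Put $Q=\{|z|<1/2,\ |w|<1\}$, and choose a smooth function $\chi\ge0$ that is positive exactly on $Q$. We measure the failure of a cycle to be vertical by
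\[h(Z):=\int_Z\chi\,\mu.\]
Since $\chi\mu$ is a smooth two-form on $X$, the function $h$ is additive and continuous on cycles.

Given $\sigma>0$, let $K_n\subset Q^n$ be the compact convex set of tuples $(z_i,w_i)_{i=1}^n$ satisfying
\[|z_i|\le1/3,\qquad|w_i|\le1/2,\qquad\operatorname{Re}z_{i+1}-\operatorname{Re}z_i\ge\sigma.\]
Only finitely many of the sets $K_n$ are non-empty.

\subsection{Analysis of holomorphic curves inside the polydisk}

The first lemma says that an almost vertical cycle has one unit of area for each point constraint.

\begin{lemma}\label{lem:vertical}
Given $M,\sigma,\epsilon>0$ there is $\delta>0$ with the following property. If an analytic cycle $Z$ in $Q$ passes through a tuple in $K_n$, and satisfies $\int_Z(\mu+\nu)\le2M$ and $h(Z)\le\delta$, then $\int_Z\nu\ge n-\epsilon$.
\end{lemma}

\begin{proof}
Otherwise there are, for some fixed $n$, cycles $Z_i$ as in the statement with $h(Z_i)\to0$ and $\int_{Z_i}\nu<n-\epsilon$. Pass to a limit $Z$, which contains a tuple in $K_n$. We have $h(Z)=0$, so $z$ is constant on each component of $Z$. Hence $Z$ contains $n$ distinct disks $\{z\}\times\operatorname{int}D_1$, and $\liminf\int_{Z_i}\nu\ge\int_Z\nu\ge n$. This is a contradiction.
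\end{proof}

The second lemma says that, once the neck is long, any definite deviation from the vertical costs the full area $a$.

\begin{lemma}\label{lem:horizontal}
Given $M,\delta>0$ there is $\rho>2$ with the following property. If an analytic cycle $Z$ in the interior of $\Delta\times D_\rho$ satisfies $\int_Z(\mu+\nu_\rho)\le M$ and $h(Z)\ge\delta/2$, then $\int_Z\mu\ge a-\epsilon$.
\end{lemma}

\begin{proof}
Suppose that $Z_i$ are counterexamples for a sequence $\rho_i\to\infty$.

We first bound their areas on compact subsets of $\operatorname{int}\Delta\times\C$. Given $R>1$, choose smooth, radial, non-negative two-forms $\nu'$ and $\nu''$ of total mass $1$ in the $w$-plane. We take $\nu'$ supported in $\operatorname{int}D_1$, and $\nu''$ compactly supported and positive on $D_R$. Then $\nu''-\nu'=dd^c\psi$ for a compactly supported function $\psi(w)$. For any $\beta(z)\ge0$ with compact support in $\operatorname{int}\Delta$, and all large $i$, Stokes' theorem gives
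\[\int_{Z_i}\beta\,\nu''=\int_{Z_i}\beta\,\nu'+\int_{Z_i}\psi\,dd^c\beta.\]
The right-hand side is at most a constant times $\int_{Z_i}(\nu_{\rho_i}+\mu)\le M$. Together with $\int_{Z_i}\mu\le M$ this is the required bound.

A subsequence therefore converges to an analytic cycle $Z$ in $\operatorname{int}\Delta\times\C$ with $h(Z)\ge\delta/2$. So $Z$ has an irreducible component $Z'$ on which $z$ is not constant. We claim that the projection of $Z'$ contains almost every point of $\Delta$. Write $Z'=\{G=0\}$ and choose $w_0$ with $G(\cdot,w_0)\not\equiv0$. On the connected set $\{z:G(z,w_0)\ne0\}$, let $R(z)\in(0,\infty]$ be the distance from $w_0$ to the zeros of $G(z,\cdot)$. By Hartogs' theorem $-\log R$ is subharmonic. It is not identically $-\infty$, since the projection of $Z'$ is open and non-empty. Hence $R$ is finite almost everywhere, which proves the claim.

The cycle $Z$ contains at most countably many lines $\{z\}\times\C$. For almost every $z$ it therefore has an isolated intersection with $\{z\}\times\C$, and so $Z_i$ meets this line for all large $i$. Fatou's lemma gives $\liminf\int_{Z_i}\mu\ge\int_\Delta\mu=a$, a contradiction.
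\end{proof}

Given $M$, $\sigma$ and $\epsilon$, we choose $\delta$ by Lemma \ref{lem:vertical} and then $\rho$ by Lemma \ref{lem:horizontal}. Let $\mathcal J$ be the space of tame almost complex structures on $X$ that agree with $J_\rho$ on $P$. It is non-empty and contractible.

\begin{proposition}\label{prop:area}
Let $J\in\mathcal J$ and let $Z$ be a $J$-cycle with $\omega(Z)\le M$.
\begin{enumerate}
\item If $h(Z)\ge\delta/2$, then $\omega(Z)\ge a-\epsilon$.
\item If $h(Z)\le\delta$ and $Z$ passes through a tuple in $K_n$, then $\omega(Z)\ge(1-\epsilon)(n-\epsilon)$.
\item If both hypotheses hold, then $\omega(Z)\ge a-\epsilon+(1-\epsilon)(n-\epsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\omega(Z)\ge\int_{Z\cap P}\mu+\int_{Z\cap P}\nu_\rho$, and both terms are non-negative. Lemma \ref{lem:horizontal} estimates the first term and Lemma \ref{lem:vertical} the second.
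\end{proof}

Part (3) is where the product structure of the polydisk matters. The model to keep in mind is the graph of $w=t\prod_{i=1}^n(z-z_i)$ with $1\ll|t|\ll\rho$, which covers $\Delta$ once and $D_1$ a total of $n$ times.

\section{Index computations and a localized count}

Fix $E\in\mathcal C$. We consider pairs $(J,\bx)$, where $J$ is any tame almost complex structure and $\bx$ is a configuration of $N(E)$ points. A \emph{solution} is a $J$-cycle in the class $E$ passing through $\bx$. The pair is \emph{regular} if every solution is smooth and regular through $\bx$. In that case there are finitely many solutions, by \ref{J2}.

\begin{lemma}\label{lem:generic}
Let $(J,\bx)$ be a pair, and let $W$ be either empty or a closed tubular neighborhood of a line which is disjoint from $\bx$. For a generic $J'$ that agrees with $J$ on $W$, the pair $(J',\bx)$ is regular and the class of every $J'$-cycle lies in $\mathcal C$. Along a generic path between two regular pairs, the solutions form a compact one-manifold whose boundary consists of the solutions at the two ends.
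\end{lemma}

\begin{proof}
Consider the simple curves of genus $g_i$ in a class $G_i$ that pass through $n_i$ specified points of $\bx$ and are not contained in $W$. By standard transversality \cite{Wendl} they form a manifold of dimension $2(c_1(G_i)+g_i-1-n_i)$ for generic $J'$. Along a generic path, where we take $W=\emptyset$, the dimension is one more. In either case the existence of such a curve, together with \ref{J1}, implies
\[0\le n_i\le c_1(G_i)+g_i-1\le N(G_i).\]
A class of positive area with $N\ge0$ lies in $\mathcal C$, by the explicit formulas for $N$. A curve inside $W$ represents a positive multiple of a line class and has $n_i=0$. So in all cases $G_i\in\mathcal C$ and $n_i\le N(G_i)$.

Now let $\sum m_iC_i$ be a solution, where $C_i$ has class $G_i$ and contains $n_i$ of the points. By \eqref{eq:N},
\[N(E)\le\sum n_i\le\sum N(G_i)\le N(E).\]
The last inequality is strict unless all $m_i=1$ and $G_i\cdot G_j=0$ for $i\ne j$. Thus equality holds throughout. In particular $n_i=N(G_i)\ge1$, so no $C_i$ lies in $W$. By \ref{J1} the $C_i$ are embedded and disjoint. The solutions are therefore smooth and transversely cut out. Compactness follows from \ref{J2}, since every limit is again a smooth solution.
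\end{proof}

Let $\mathcal U(E)$ be the set of pairs for which no solution has $h=\delta$. It is open by \ref{J2}.

\begin{proposition}\label{prop:count}
There is a locally constant function $v_E\colon\mathcal U(E)\to\Z/2$ whose value at a regular pair is the number of solutions with $h<\delta$.
\end{proposition}

\begin{proof}
Regular pairs are dense. Two regular pairs in the same path component of $\mathcal U(E)$ are joined by a generic path in $\mathcal U(E)$. The condition $h<\delta$ is open and closed on the resulting compact one-manifold, so it selects an even number of boundary points.
\end{proof}

For $E=0$ the only solution is the empty cycle, and $v_0=1$.

\section{Split curves arising from the foliation by lines}

We now compare the solutions in two classes that differ by a line class. A line $F$ of self-intersection $e\in\{0,1\}$ will be called \emph{standard} if $J$ is integrable near $F$, and a neighborhood of $F$ is biholomorphic to a neighborhood of the zero-section of $\mathcal O(e)\to\CP^1$. Observe that $N(F)=e+1$.

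\subsection{Standard lines through the polydisk}

\begin{lemma}\label{lem:standard}
Given a line class of square $e$ and $e+1$ points of $Q$, there is $J\in\mathcal J$ for which a standard line in this class passes through the points.
\end{lemma}

\begin{proof}
After shrinking $P^+$, choose a tame $J_0$ that agrees with $J_\rho$ on $P^+$ and is generic elsewhere. Every closed curve leaves the closure of $P^+$, so there are no spheres of negative self-intersection. By \ref{J4} there is a line $F$ through the points.

The curve $F\cap P^+$ is a closed complex submanifold of the Stein manifold $P^+$. By the Docquier--Grauert theorem \cite{DocquierGrauert} it has a holomorphic tubular neighborhood. Extend the holomorphic structure of the normal bundle from a neighborhood of $F\cap P$ to all of $F$; the result is isomorphic to $\mathcal O(e)$. Next, extend the tubular neighborhood map from a neighborhood of $F\cap P$ to a smooth tubular neighborhood of $F$ whose differential is complex linear along $F$. This gives an integrable structure near $F$ that agrees with $J_0$ on $TX|_F$ and near $F\cap P$. Interpolate between it and $J_0$ in a thin neighborhood of $F$. The result is $C^0$-close to $J_0$, hence tame, and it is unchanged on $P$.
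\end{proof}

\subsection{Attaching a line}

\begin{proposition}\label{prop:glue}
Let $F$ be a standard line of square $e$. Let $C$ be a smooth $J$-cycle in the class $E'$ which is transverse to $F$ and regular through a configuration $\bx'$ disjoint from $F$. Put $k=E'\cdot F$, and let $\bx''$ be a configuration of $k+e+1$ points of $F\setminus C$.
\begin{enumerate}
\item Every sufficiently small neighborhood of $C+F$ in the space of $J$-cycles contains exactly one cycle through each configuration close enough to $(\bx',\bx'')$.
\item Given finitely many such $C$, with the same $\bx'$ and $\bx''$, there are configurations arbitrarily close to $(\bx',\bx'')$ for which all the resulting cycles are smooth.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Reductions.} A small motion of $\bx'$ can be undone by a diffeomorphism supported away from $F$. If $e=1$, a small motion of one chosen point $q$ of $\bx''$ can be undone by a projective transformation of the standard neighborhood, cut off away from $F$. Both operations change $J$ slightly, and only outside a neighborhood of $F$. We may thus keep $\bx'$ and $q$ fixed, provided that we allow such a change of $J$ as an additional parameter below.

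If $e=1$ we then blow up $q$. The cycles through $q$ close to $C+F$ correspond to the cycles close to the proper transform of $C+F$, and the proper transform of $F$ has a product neighborhood. So we may assume that $e=0$ and that $\bx''$ has $k+1$ points.

Choose holomorphic coordinates $(\zeta,y)\in\CP^1\times\{|y|<2\}$ on a small neighborhood $U$ of $F=\{y=0\}$, disjoint from $\bx'$ and from the region where $J$ varies. We arrange that $C\cap U$ is the union of $k$ disjoint graphs $\zeta=g_j(y)\in\C$, and that $\bx''$ consists of points with $\zeta\ne\infty$. The nearby positions of these points are written $(u_i,\eta_i)$, $i=0,\dots,k$, so that $\eta=0$ at $\bx''$.

\emph{Step 2: Cycles near $F$.} Fix $0<\alpha<1$. Let $f=(f_1,\dots,f_k)$ be a small tuple of holomorphic functions on the unit disk, of class $C^{1,\alpha}$ up to the boundary, and put
\[p_f(\zeta,y)=\prod_{j=1}^k(\zeta-g_j(y)-f_j(y)).\]
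For $b\in\C$ and a polynomial $t(\zeta)$ of degree less than $k$, consider the divisor
\[\Gamma(f,b,t)=\{(y-b)\,p_f(\zeta,y)+t(\zeta)=0\}\subset\CP^1\times\{|y|\le1\}.\]
We claim that a cycle $Z$ close to $C+F$ restricts to $\Gamma(f,b,t)$ for a unique small triple $(f,b,t)$.

Indeed, $Z\cap U$ is defined by an equation $\sum_{i=0}^ka_i(y)\zeta^i=0$, which is unique up to a nowhere vanishing factor. By \ref{J2}, over $|y|\le3/2$ the cycle $Z$ meets $\{\zeta=\infty\}$ in a single transverse point $y=b$. There we may normalize $a_k=y-b$. On the circle $|y|=3/2$ the roots are close to the $g_j$. By the maximum principle the $a_i$ are then close to the coefficients of $y\,p_0$ on the whole disk. Dividing each $a_i$ by $y-b$ with remainder gives a small $t$ and a monic polynomial close to $p_0$. Since $p_0$ has simple roots, this polynomial is $p_f$ for a unique small $f$.

\emph{Step 3: The points near $F$.} The divisor $\Gamma(f,b,t)$ contains the points $(u_i,\eta_i)$ precisely when
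\begin{equation}\label{eq:points}
(\eta_i-b)\,p_f(u_i,\eta_i)+t(u_i)=0,\qquad i=0,\dots,k.
\end{equation}
At $f=b=t=\eta=0$, the derivative in $(b,t)$ evaluates the polynomial $t-b\,p_0(\cdot,0)$, of degree at most $k$, at $k+1$ distinct points. It is therefore an isomorphism. So \eqref{eq:points} determines $(b,t)$ as a smooth function of $(f,u,\eta)$, which vanishes when $\eta=0$. Its derivative in $\eta$ there is an isomorphism, because $p_0(u_i,0)\ne0$.

Over the annulus $1/2\le|y|\le1$ the resulting divisor consists of $k$ graphs $\zeta=g_j+f_j+r_j$. Here $r=r(f,u,\eta)$ is a tuple of holomorphic functions that depends smoothly on its arguments in the $C^{1,\alpha}$ norm, and $r=0$ when $\eta=0$.

\emph{Step 4: Matching.} Choose the tubular neighborhood of $C$ in \ref{J3} so that, over the $k$ disks $C\cap\{|y|\le1\}$, a section $\xi=(\xi_j)$ corresponds to the graphs $\zeta=g_j+\xi_j$. On these disks we may take $\mathcal F(\xi)=\dbar\xi$. Let $\beta(y)$ be a smooth function equal to $0$ for $|y|\le0.6$ and to $1$ for $|y|\ge0.9$. Let $\Pi$ denote the Cauchy integral over $|y|=1$, which is bounded on $C^{1,\alpha}$. For a small $f$, and a small $C^{1,\alpha}$ section $\xi$ vanishing at $\bx'$, consider the system
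\begin{equation}\label{eq:system}
\mathcal F(\xi)=r\,\dbar\beta,\qquad f=\Pi(\xi-\beta r),\qquad\text{where } r=r(f,u,\eta).
\end{equation}

For a solution of \eqref{eq:system}, $\xi-\beta r$ is holomorphic on the disks and hence equal to $f$. Thus $\xi=f+r$ near $|y|=1$. The graph of $\xi$ outside the disks and the divisor $\Gamma(f,b,t)$ then fit together to form a $J$-cycle through all the points. Conversely, let a cycle close to $C+F$ pass through the points. It determines $f$ by Step 2, and determines $\xi$ outside the disks by \ref{J2}. Setting $\xi=f+\beta r$ on the disks gives a small solution of \eqref{eq:system}. These two constructions are inverse to each other.

When $\eta=0$ the system reads $\mathcal F(\xi)=0$, $f=\Pi\xi$. Its linearization at $(\xi,f)=0$ is an isomorphism, since $C$ is regular through $\bx'$. Part (1) follows from the implicit function theorem.

\emph{Step 5: Smoothness.} Keep all other parameters fixed and let $\eta=s\eta^0$ with $s\to0$. Then $f=O(s)$, and $(b,t)=s(b^0,t^0)+O(s^2)$, where $\eta^0\mapsto(b^0,t^0)$ is an isomorphism. For $\eta^0$ outside finitely many hyperplanes we have $t^0(g_j(0))\ne0$ for all $j$, and this can be arranged for finitely many $C$ at once. Near the node $(g_j(0),0)$, the defining function of $\Gamma$ has a single critical point, with critical value $s\,t^0(g_j(0))+O(s^2)\ne0$. So the cycle is smooth there for small $s\ne0$. Away from the nodes it is smooth by \ref{J2}. This proves (2).
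\end{proof}

\section{The obstructions}

\subsection{Proof of Theorem \ref{thm:main}}

Put $n_j=N(E_{j-1})+N(F_j)$, so that $n_j\le N(E_j)$ by \eqref{eq:N}. Assume, for a contradiction, that $\omega(E_j)<a+n_j$ for every $j$.

This assumption and the hypotheses of the theorem are strict inequalities, so they persist if $\omega$ is multiplied by a number slightly greater than $1$. We may therefore suppose that a neighborhood of the closed polydisk $P$ is embedded in $X$. Choose $\epsilon$ so small that, for all $j$,
\begin{gather*}
\omega(F_j)<a-\epsilon,\qquad\omega(E_j)<a-\epsilon+(1-\epsilon)(n_j-\epsilon),\\
\omega(E_r)<(1-\epsilon)(N(E_r)-\epsilon).
\end{gather*}
Take $M=\omega(E_r)$ and $\sigma=1/(20N(E_r))$, and let $\delta$, $\rho$ and $\mathcal J$ be as in Section \ref{sec:splitting}. By Proposition \ref{prop:area}, every $J\in\mathcal J$ has the following properties.
\begin{enumerate}[label=(\alph*)]
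\item Every $J$-cycle in the class $F_j$ satisfies $0\le h<\delta/2$.
\item No $J$-cycle in the class $E_j$ through a tuple in $K_{n_j}$ satisfies $\delta/2\le h\le\delta$.
\item No $J$-cycle in the class $E_r$ through a tuple in $K_{N(E_r)}$ satisfies $h\le\delta$.
\end{enumerate}
By \ref{J2} and the compactness of the sets $K_n$, properties (b) and (c) also hold on an open neighborhood $\mathcal J'$ of $\mathcal J$ in the space of all tame structures. We take $\mathcal J'$ to be path connected.

Let $\Omega_j$ be the set of configurations of $N(E_j)$ points whose first $n_j$ points form a tuple in $K_{n_j}$. It is path connected, since $K_{n_j}$ is convex and the other points move freely. By (b) we have $\mathcal J'\times\Omega_j\subset\mathcal U(E_j)$. Hence $v_{E_j}$ takes a single value $v_j$ on this set. We have $v_0=1$, while $v_r=0$ by (c). It therefore suffices to prove that $v_j=v_{j-1}$ for every $j\ge1$.

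Write $E=E_j$, $E'=E_{j-1}$, $e=F_j\cdot F_j$ and $k=E'\cdot F_j$. By Lemma \ref{lem:standard} there is $J_1\in\mathcal J$ with a standard line $F$ in the class $F_j$ through the point $(z,w)=(1/10,0)$, and also through $(1/5,0)$ if $e=1$. Choose a tuple $\bx'$ in the interior of $K_{N(E')}$, disjoint from $F$, all of whose points have $\operatorname{Re}z<0$. By Lemma \ref{lem:generic} there is $J\in\mathcal J'$, equal to $J_1$ near $F$, such that $(J,\bx')$ is regular for $E'$ and all $J$-cycles have classes in $\mathcal C$.

Let $C_1,\dots,C_s$ be the solutions for $E'$. By (b), each has either $h(C_i)<\delta/2$ or $h(C_i)>\delta$. The number of those of the first kind is $v_{j-1}$ modulo two.

Replace $F$ by a generic nearby line in its standard neighborhood, so that it is transverse to all $C_i$. It is still $J_1$-holomorphic, so (a) applies to it. Choose a configuration $\bx''$ of $k+e+1$ points of $F\setminus\bigcup C_i$, the first $e+1$ of which are close to $(1/10,0)$ and, if $e=1$, to $(1/5,0)$. By \eqref{eq:N} the configuration $(\bx',\bx'')$ has $N(E)$ points, and it lies in the interior of $\Omega_j$.

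A $J$-cycle in the class $E$ through $(\bx',\bx'')$ meets $F$ in at least $k+e+1>E\cdot F$ points. By positivity of intersection it contains $F$, and what remains is a cycle in the class $E'$ through $\bx'$. Thus the solutions for $E$ at this configuration are exactly
\[C_1+F,\ \dots,\ C_s+F.\]
By (a), we have $h(C_i+F)<\delta$ if $C_i$ is of the first kind, and $h(C_i+F)>\delta$ otherwise.

By \ref{J2} and Proposition \ref{prop:glue}(1), every configuration $\bx$ close to $(\bx',\bx'')$ has exactly $s$ solutions, one near each $C_i+F$. The number of those with $h<\delta$ is therefore $v_{j-1}$ modulo two. By Proposition \ref{prop:glue}(2), all solutions are smooth for $\bx$ in some non-empty open subset of these configurations.

Finally, by \ref{J3} the smooth $J$-cycles in the class $E$ with $N(E)$ marked points form a manifold of dimension $4N(E)$. The evaluation map from this manifold to $X^{N(E)}$ is a local diffeomorphism at $(C,\bx)$ exactly when $C$ is regular through $\bx$. Sard's theorem provides an $\bx$ in our open subset for which $(J,\bx)$ is regular. Proposition \ref{prop:count} now gives $v_j=v_{j-1}$. \qed

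\subsection{Proof of the obstruction in Theorem \ref{thm:polydisk}}\label{sec:polyobstruction}

Suppose that $P(1,a)\into P(c,d)$, where $1\le c\le d$ and $c=n+\theta$. We show that
\begin{equation}\label{eq:bound}
a\le\max\{d,\ n(d-1+\theta)\}.
\end{equation}
For $n\ge2$ the maximum is attained by the second term, as required.

We may assume that $a>d$. Compactify $P(c,d)$ to $S^2\times S^2$ with $\omega(A)=d$ and $\omega(B)=c$. Apply Theorem \ref{thm:main} to the sequence that consists of $n-1$ copies of $B$, then $n$ copies of $A$, and then a large number of copies of $B$. Since $c<n+1$, the hypothesis
\[\omega(nA+mB)=nd+mc<(n+1)(m+1)-1\]
holds for large $m$. The inequality provided by the theorem is of one of three types.
\begin{itemize}
\item If $E_j=mB$ with $m\le n-1$, then
\[a\le mc-m\le n(d-1).\]
\item If $E_j=iA+(n-1)B$ with $1\le i\le n$ and $F_j=A$, then
\[a\le id+(n-1)c-in\le n(d-n)+(n-1)c=n(d-1)+(n-1)\theta.\]
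\item If $E_j=nA+mB$ with $m\ge n$ and $F_j=B$, then
\[a\le nd+mc-(n+1)m=nd-m(1-\theta)\le n(d-1+\theta).\]
\end{itemize}
Each of these implies \eqref{eq:bound}. \qed

\subsection{Proof of the lower bound in Theorem \ref{thm:ball}}

Suppose that $P(1,a)\into B^4(c)\subset\CP^2$, where $\omega(\ell)=c$ and $a\ge7/2$. If $c\ge a$, then $c\ge(a+1)/3+2$, which is the term $m=3$ of the minimum. If $c<a$, apply Theorem \ref{thm:main} with all $F_j=\ell$ and with $r>2c-3$. For some $m\ge1$ we obtain
\[mc\ge a+\tfrac12(m-1)(m+2)+2=a+1+\tfrac12m(m+1),\]
as claimed. The inequality of arithmetic and geometric means then gives $c\ge\sqrt{2a+2}+1/2$. \qed

\subsection{Proof of Corollary \ref{cor:fill}}

For $a\ge7/2$ we have just seen that $c_B(a)>\sqrt{2a}$. For $1\le a\le2$ we have $c_B(a)=1+a>\sqrt{2a}$ by \cite{HutchingsBeyond}. For $2\le a\le7/2$ it follows that $c_B(a)\ge3>\sqrt{2a}$.

Now suppose that $P(1,a)\into P(c,d)$ with $c\le d$ and $cd=a$. Gromov's non-squeezing theorem gives $c\ge1$. If $c\ge2$, then \eqref{eq:bound} yields
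\[cd-a\ge n+\theta(d-n)>0,\]
which is impossible. So $c<2$, and \eqref{eq:bound} yields $a\le d$. Hence $c=1$ and $d=a$. \qed

\section{Constructing the embeddings}\label{sec:embeddings}

\subsection{Spiralling}

Choose a smooth non-decreasing function $\kappa\colon\R\to\R$ that vanishes on $[0,1]$ and satisfies $\kappa(t+2)=\kappa(t)+1$. Its derivative is $2$-periodic and has integral $1$ over a period. Given an integer $n\ge1$ and a positive continuous function $b$ on $(0,2n-1)$ with integral $a$, put
\[S=\{(s,t):0<t<2n-1,\ 0<s<b(t)\}.\]
This is a simply connected domain of area $a$. Hence $S\times(0,1)^2$, with the form $ds\wedge dt+du\wedge dv$, is symplectomorphic to $P(1,a)$. Define
\begin{gather*}
\Phi\colon S\times(0,1)^2\to(\R\times\R/2\Z)\times\R^2,\\
\Phi(s,t,u,v)=\big(s+\kappa'(t)v,\ [t],\ u+\kappa(t),\ v\big).
\end{gather*}
The map $\Phi$ is symplectic, because the two cross terms $\kappa'\,dv\wedge dt$ and $\kappa'\,dt\wedge dv$ cancel. It is also injective. Two points with the same image have $t$-coordinates that differ by $2j$ for some integer $j$. Their $u$-coordinates then differ by $j$, and so $j=0$.

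The image winds $n$ times around the cylinder $\R\times\R/2\Z$. We call the interval $2j-2\le t\le2j-1$ the $j$-th \emph{lap}. During this lap the last two coordinates of $\Phi$ lie in $Q_j:=(0,j)\times(0,1)$, and at all times they lie in $Q_n$.

\subsection{Proof of the existence statement in Theorem \ref{thm:polydisk}}

By our convention for $\into$, it suffices to embed $P(1,a)$ into $P(n,d)$ when $a<n(d-1)$. Take $b$ to be $2$-periodic, with almost all of its integral concentrated in the laps. Then $\int_0^2b$ is as close to $a/n$ as we wish. The image of $\Phi$ lies in $R\times Q_n$, where
\[R=\{0<s<b(t)+\kappa'(t)\}\subset\R\times\R/2\Z\]
is an annulus of area $\int_0^2b+1<d$. This annulus embeds into $D^2(d)$ by an area-preserving map, and $Q_n$ is symplectomorphic to $D^2(n)$. \qed

\subsection{Proof of the upper bound in Theorem \ref{thm:ball}}

The minimum is attained at the integer $m$ with $m(m-1)/2<a\le m(m+1)/2$. Let $c>a/m+(m+3)/2$. Then
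\[c>m+1\qquad\text{and}\qquad a<\sum_{j=1}^m(c-j-1).\]
Choose smooth $2$-periodic functions $b_1>\dots>b_m>0$ such that $\int_0^2b_j<c-j-1$ for each $j$, while $\sum_j\int_0^1b_j>a$. The nested annuli
\[R_j=\{0<s<b_j(t)+\kappa'(t)\}\]
have areas less than $c-j$.

Take $n=m$, and choose $b$ with integral $a$ so that $b\le b_j$ on the $j$-th lap and $b\le b_m$ between the laps. The image of $\Phi$ then lies in $\bigcup_jR_j\times Q_j$.

Foliate $R_1$ by graphs over $\R/2\Z$, including the upper boundaries of $R_2,\dots,R_m$. Action-angle coordinates for this foliation give an area-preserving embedding of $R_1$ into $\C$ that takes each $R_j$ into $D^2(c-j)$. Likewise, $(u,v)\mapsto\sqrt{u/\pi}\,e^{2\pi iv}$ is an area-preserving embedding of $Q_m$ that takes each $Q_j$ into $D^2(j)$. The product of these two maps takes every $R_j\times Q_j$ into $B^4(c)$. \qed

\end{document}
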